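\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\SO}{{\operatorname{SO}}}
\newcommand{\SU}{{\operatorname{SU}}}
\newcommand{\Ad}{{\operatorname{Ad}}}
\newcommand{\Lie}{{\operatorname{Lie}}}
\newcommand{\quo}{/\!\!/}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture A}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Topological Generation by Conjugacy Classes]
{Fixed Points and Topological Generation in Simple Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


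\begin{abstract}
Let $C_1,\ldots,C_t$ be non-central conjugacy classes of a simple algebraic
group $G$ over an algebraically closed field that is not algebraic over a
finite field. We prove that some elements $x_i\in C_i$ generate a Zariski dense
subgroup if and only if $\sum_i\dim (G/H)^{x_i}<(t-1)\dim G/H$ for every
maximal closed subgroup $H$ of positive dimension. This proves a conjecture of
Burness, with no restriction on the type of $G$, the characteristic or the
orders of the elements. In characteristic zero or good characteristic, the
inequalities for parabolic $H$ decide whether $C_1\cdots C_t$ is dense. As an
application we determine which products of conjugacy classes in a compact
simple Lie group have an interior point, and show that the corresponding
convolution then has a square integrable density.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
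\section{Introduction} \label{sec:intro}

The following conjecture comes from the work of Burness \cite{Bu} on generation
of the exceptional groups. Elements of an algebraic group \emph{topologically
generate} it if the subgroup they generate is Zariski dense, and $\Omega^x$
denotes the fixed locus of $x$ on a variety $\Omega$.

\begin{conj}[Burness]
 Let $G$ be a simple algebraic group over an algebraically closed field that is
 not algebraic over a finite field, and let $x_1,\ldots,x_t\in G$ be
 non-central, $t\ge2$. Then $G$ is topologically generated by suitable
 conjugates of $x_1,\ldots,x_t$ if and only if
 $$\sum_{i=1}^t\frac{\dim (G/H)^{x_i}}{\dim G/H}<t-1$$
 for every maximal closed subgroup $H$ of positive dimension.
\end{conj}

The setting of \cite{Bu} is that of elements of prime order. We have left that
restriction out, since it will play no part. Only finitely many inequalities
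are involved, as the subgroups $H$ fall into finitely many conjugacy classes
\cite{LS}.

Put $C_i=x_i^G$ and $X=C_1\times\cdots\times C_t$. For a closed subgroup $H$ of
$G$ define
$$\delta(H)=(t-1)\dim G/H-\sum_{i=1}^t\dim(G/H)^{x_i},$$
where $\dim\emptyset=-\infty$. This is the expected codimension in $X$ of the
set of tuples with a common fixed point on $G/H$. The inequality in
Conjecture~A says that $\delta(H)>0$. Our main result is:

\begin{thm}   \label{thm:main}
 Conjecture A holds. More precisely, under its hypotheses the following are
 equivalent:
 \begin{enumerate}[\rm(i)]
  \item some tuple in $X$ topologically generates $G$;
  \item the tuples which topologically generate $G$ are dense in $X$;
  \item $\delta(H)>0$ for every maximal closed subgroup $H$ of positive
   dimension;
  \item $\delta(H)>0$ for every proper closed subgroup $H$ which is parabolic
   or has reductive identity component.
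 \end{enumerate}
\end{thm}

The sufficiency of (iii) is due to Burness, Gerhardt and Guralnick \cite{BGG1}.
They used it to show that any five non-central classes of an exceptional group
(any four for $G_2$) contain topological generators. Complete answers to the
generation problem have been obtained by Gerhardt \cite{Ge} for $\SL_n$, by
Burness, Gerhardt and Guralnick \cite{BGG2} for symplectic and orthogonal
groups when the $x_i$ have prime order modulo the center, and by Burness
\cite{Bu} for unipotent elements of prime order in exceptional groups. These
results are proved case by case.

The new point in Theorem~\ref{thm:main} is necessity. A dimension count alone
does not give it: $\delta(H)$ can be negative while a generic tuple has no
fixed point on $G/H$ (Example~\ref{ex:excess}). In that situation the theorem
says that some other subgroup prevents generation. The next result separates
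the roles of the two kinds of maximal subgroup. Call a tuple \emph{irreducible}
if its entries do not lie in a common proper parabolic subgroup.

\begin{thm}   \label{thm:irred}
 Let $G$ be a simple algebraic group over any algebraically closed field.
 Then $X$ contains an irreducible tuple if and only if $\delta(P)>0$ for every
 maximal parabolic subgroup $P$. When this is so, the following hold.
 \begin{enumerate}[\rm(a)]
  \item If $P$ is a proper parabolic subgroup with Levi subgroup $L$, then
   $2\delta(P)>\dim Z(L)$.
  \item If $H$ is a closed subgroup with $H^\circ$ reductive, then
   $\delta(H)\ge0$. Equality holds if and only if every irreducible tuple in
   $X$ is conjugate to a tuple in $H^t$.
 \end{enumerate}
\end{thm}

This also tells us when a product of classes is dense, and shortens the list of
subgroups to be tested.

\begin{cor}   \label{cor:dense}
 Suppose that the characteristic is zero or good for $G$.
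 \begin{enumerate}[\rm(a)]
  \item The product $C_1\cdots C_t$ is dense in $G$ if and only if
   $\delta(P)>0$ for every maximal parabolic subgroup $P$.
  \item In Theorem~\ref{thm:main}{\rm(iii)} it suffices to consider those $H$
   which contain a maximal torus of $G$.
 \end{enumerate}
\end{cor}

Our method comes from Guralnick, Malle and Tiep \cite[\S5]{GMT}. To show that a
product of two classes meets infinitely many classes, they replace the two
classes by smaller ones in their closures, chosen inside a reductive subgroup
of semisimple rank one. They find a one-parameter family of invariants there,
and use the fact that the passage from the subgroup to $G$ is finite-to-one on
invariants. We allow Levi subgroups of every rank and count the parameters.
Nothing is then lost in the degeneration:

\begin{thm}   \label{thm:moduli}
 Let $G$ be a connected reductive group and let $C_1,\ldots,C_t$ be conjugacy
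 classes of $G$. The image of $C_1\times\cdots\times C_t$ in the quotient
 $G^t\quo G$ by simultaneous conjugation has dimension
 $$\max\Bigl(\,\sum_{i=1}^t\dim E_i-\dim[L,L]\Bigr),$$
 where $L$ runs over the Levi subgroups of $G$, including $G$ itself, and $E_i$
 runs over the conjugacy classes of $L$ contained in $\overline{C_i}$.
\end{thm}

The other main ingredient is Lusztig's bound for the intersection of a class
with a coset of a unipotent radical. For quivers, a similar comparison of
parameter counts with those of Levi subgroups appears in Crawley-Boevey's
criterion for the existence of simple representations \cite{CB}.

Our last results concern compact groups. Ragozin \cite{Ra} showed that a
convolution of sufficiently many invariant measures on non-central classes is
absolutely continuous. One would like to know exactly which convolutions have
this property. Let $K$ be a compact connected simple Lie group with maximal
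torus $T$, root system $\Phi$ and Weyl group $W$. For non-central $x_i\in T$
let $\Phi_i$ be the set of roots which are trivial on $x_i$, and let $\mu_i$ be
the invariant probability measure on $x_i^K$.

\begin{thm}   \label{thm:compact}
 The following are equivalent:
 \begin{enumerate}[\rm(i)]
  \item $x_1^K\cdots x_t^K$ has non-empty interior;
  \item $\mu_1*\cdots*\mu_t$ is absolutely continuous;
  \item $\mu_1*\cdots*\mu_t$ has a density in $L^2(K)$;
  \item for every subsystem $\Psi$ of $\Phi$ spanned by all but one of the
   simple roots,
   \begin{equation}   \label{eq:roots}
    \sum_{i=1}^t\max_{w\in W}|w\Phi_i\setminus\Psi|<(t-1)\,|\Phi\setminus\Psi|.
   \end{equation}
 \end{enumerate}
\end{thm}

Wright \cite{Wr} introduced condition (iv) as a sufficient condition for
absolute continuity, and settled the case of $\SU(n)$. The equivalence of (ii)
and (iii) is known as the $L^2$-singular dichotomy. Gupta and Hare \cite{GH1}
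proved it for powers of a single class in a classical group. Hare and He
\cite{HH} proved its analog for Lie algebras and transferred it to certain
classes of the group. For sums of adjoint orbits in the classical Lie algebras,
absolute continuity was decided in \cite{GH2} apart from one family in type
$D_n$, which we treat in Example~\ref{ex:Dn}. The corresponding question for
symmetric spaces asks when the product formula for spherical functions has a
density (see \cite{GS} for type $A$). It has the same answer:

\begin{cor}   \label{cor:symm}
 Let $\cG$ be a connected non-compact simple Lie group with finite center, let
 $\cK$ be a maximal compact subgroup and let $\fa$ be a corresponding Cartan
 subspace. Let $\Phi$ be the system of indivisible restricted roots. For
 non-zero $a_1,\ldots,a_t\in\fa$ put
 $\Phi_i=\{\alpha\in\Phi\mid\alpha(a_i)=0\}$. Then
 $\cK e^{a_1}\cK\cdots\cK e^{a_t}\cK$ has non-empty interior if and only if
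 condition {\rm(iv)} of Theorem~\ref{thm:compact} holds.
\end{cor}

Section~\ref{sec:prelim} collects the results we quote and a few lemmas. The
degeneration argument is carried out in Section~\ref{sec:degen}, and
Theorems~\ref{thm:irred} and~\ref{thm:main} are deduced from it in
Section~\ref{sec:gen}. Section~\ref{sec:dense} deals with dense products,
Section~\ref{sec:ex} gives examples, and Section~\ref{sec:compact} treats
compact groups and symmetric spaces.

Two things are not done here. We do not turn the inequalities into explicit
lists of classes, as is done for the cases treated in \cite{BGG2, Bu, Ge}. Nor
do we know whether Corollary~\ref{cor:dense} holds in bad characteristic.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Classes, tuples and parabolic subgroups}   \label{sec:prelim}

We work over an algebraically closed field $k$ of characteristic $p\ge0$.
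Subgroups are closed. A group $H$ is called \emph{reductive} if $H^\circ$ is,
so it may be disconnected or even finite. An \emph{$H^\circ$-class} is an orbit
of $H^\circ$ acting on $H$ by conjugation. It is an irreducible variety and
lies in a single coset of $H^\circ$.

Let $H$ be reductive and let $\lambda$ be a cocharacter of $H$. The elements
$h\in H$ for which
$$c_\lambda(h)=\lim_{a\to0}\lambda(a)h\lambda(a)^{-1}$$
exists form a subgroup $P_\lambda=L_\lambda\ltimes U_\lambda$. Here $L_\lambda$
is the centralizer of $\lambda$, which is reductive, $U_\lambda$ is the
unipotent radical, and $c_\lambda$ is the projection onto $L_\lambda$. The
group $P_\lambda^\circ$ is parabolic in $H^\circ$, we have
$\dim H=\dim L_\lambda+2\dim U_\lambda$, and $P_\lambda=H$ precisely when
$\lambda$ is central in $H$ (see \cite[\S6]{BMR}). Since $P_\lambda$ normalizes
$P_\lambda^\circ$, and $P_\lambda^\circ$ has finite index in its normalizer,
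the groups $P_\lambda$ fall into finitely many classes under $H^\circ$.

Let $\pi_H:H^t\to H^t\quo H$ be the affine quotient by simultaneous
conjugation. We shall use three results from the literature, each valid for
disconnected groups and in every characteristic.

\begin{thm}[Vinberg \cite{Vi}, Martin {\cite[Thm.~1.1]{Ma}}]   \label{thm:finite}
 If $H\le H'$ are reductive groups, then the natural morphism
 $H^t\quo H\to (H')^t\quo H'$ is finite.
\end{thm}

For a non-empty subset $Y$ of $H^t$ put
$$m(Y)=\dim\overline{\pi_H(Y)}.$$
By Theorem~\ref{thm:finite} this number is unchanged if $H$ is replaced by a
reductive overgroup $H'$, and $\pi_{H'}(H^t)$ is closed. Also
$m(Y')\le m(Y)$ whenever $Y'\subseteq\overline Y$.

\begin{thm}[Guralnick \cite{Gu}]   \label{thm:fusion}
 If $H$ is a reductive subgroup of a linear algebraic group $H'$, then each
 conjugacy class of $H'$ meets $H$ in finitely many conjugacy classes of $H$,
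 and hence in finitely many $H^\circ$-classes.
\end{thm}

\begin{thm}[Lusztig {\cite[Prop.~1.2]{Lu1}, \cite[Prop.~4.2]{Lu2}}]
 \label{thm:lusztig}
 Let $H$ be reductive, $D$ an $H^\circ$-class in $H$ and $\lambda$ a
 cocharacter of $H$. If $E$ is an $L_\lambda^\circ$-class in $L_\lambda$ and
 $z\in E$, then
 $$\dim(D\cap zU_\lambda)\le\tfrac12(\dim D-\dim E).$$
\end{thm}

We need the last result in the following form.

\begin{lem}   \label{lem:half}
 Let $H$ be reductive and let $D$ be an $H^\circ$-class which meets
 $P=P_\lambda$. Then $c_\lambda(D\cap P)$ is a finite union of
 $L_\lambda^\circ$-classes, all contained in $\overline D$. At least one of
 them, say $E$, satisfies
 $$\dim(D\cap P)\le\tfrac12(\dim D+\dim E).$$
\end{lem}

\begin{proof}
The set $c_\lambda(D\cap P)$ is stable under $L_\lambda^\circ$, and it lies in
$\overline D$ by the definition of $c_\lambda$. Embed $H$ in some $\GL_n$. All
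elements of $\overline D$ have the same characteristic polynomial, so they lie
in finitely many classes of $\GL_n$. Theorem~\ref{thm:fusion}, applied to
$L_\lambda\le\GL_n$, gives the first assertion. By Theorem~\ref{thm:lusztig},
the part of $D\cap P$ lying over a class $E$ has dimension at most
$\dim E+\frac12(\dim D-\dim E)$. One of these finitely many parts has the same
dimension as $D\cap P$.
\end{proof}

Call a tuple $y\in H^t$ \emph{stable} if it lies in no $P_\lambda^t$ with
$P_\lambda\ne H$. For a simple group, stable and irreducible mean the same. The
next lemma goes back to Richardson \cite{Ri2}.

\begin{lem}   \label{lem:stable}
 Let $H$ be reductive.
 \begin{enumerate}[\rm(a)]
  \item The stable tuples form an open subset of $H^t$. An irreducible
   subvariety of $H^t$ with no stable tuple is contained in
   $H^\circ\cdot P_\lambda^t$ for a single $\lambda$ with $P_\lambda\ne H$.
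  \item If $y$ is stable, then the fiber of $\pi_H$ through $y$ is the orbit
   $H\cdot y$, and it has dimension $\dim H-\dim Z(H)$.
 \end{enumerate}
\end{lem}

\begin{proof}
Each set $H^\circ\cdot P_\lambda^t$ is closed, because
$H^\circ/P_\lambda^\circ$ is complete. There are only finitely many such sets,
and (a) follows.

If $y$ is stable, then only central cocharacters have a limit at $y$. By the
Hilbert--Mumford theorem \cite[Thm.~1.4]{Ke} its orbit is closed. The orbit is
therefore affine, so $C_H(y)$ is reductive \cite{Ri1}. Every cocharacter of
$C_H(y)$ is central in $H$, whence $C_H(y)^\circ=Z(H)^\circ$. Thus $H\cdot y$
has dimension $\dim H-\dim Z(H)$, and no orbit has larger dimension. Any orbit
in the same fiber has $H\cdot y$ in its closure, and so is equal to it.
\end{proof}

Now let $G$ and $X$ be as in the introduction. For a subgroup $H$ of $G$ set
$$e(H)=\dim(X\cap H^t)-\dim H,$$
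so that $e(G)=\dim X-\dim G$. Let $X_H$ be the set of tuples in $X$ which are
conjugate to a tuple in $H^t$. The following count is standard (compare
\cite{LLS, BGG1}).

\begin{lem}   \label{lem:count}
 We have $\delta(H)=e(G)-e(H)$ and $\dim\overline{X_H}\le\dim X-\delta(H)$.
\end{lem}

\begin{proof}
Projecting $\{(g,\omega)\in C_i\times G/H\mid g\omega=\omega\}$ to its two
factors gives
$$\dim C_i+\dim(G/H)^{x_i}=\dim G/H+\dim(C_i\cap H).$$
Summing over $i$ proves the first claim. The set $X_H$ is the image in $X$ of
the variety of pairs $(y,\omega)\in X\times G/H$ such that every entry of $y$
fixes $\omega$. This variety has dimension
$\dim G/H+\dim(X\cap H^t)=\dim X-\delta(H)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degeneration to Levi subgroups}   \label{sec:degen}

A variety with an action of a reductive group can have far fewer invariants
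than a count of dimensions suggests. We show that this never happens for a
product of classes.

\begin{prop}   \label{prop:key}
 Let $H$ be reductive, let $D_1,\ldots,D_t$ be $H^\circ$-classes in $H$, and
 put $Y=D_1\times\cdots\times D_t$. Then
 $$m(Y)\ge\dim Y-\dim H+\dim Z(H).$$
 Equality holds if $Y$ contains a stable tuple.
\end{prop}

\begin{proof}
Suppose first that $Y$ contains a stable tuple. By Lemma~\ref{lem:stable} the
stable tuples form a dense open subset of $Y$. On this subset the non-empty
fibers of $\pi_H$ are finite unions of $H^\circ$-orbits of dimension
$\dim H-\dim Z(H)$. This gives equality.

For the inequality we use induction on $\dim H$. Replace $H$ by the subgroup
generated by $H^\circ$ and the $D_i$. This changes neither $\dim H$ nor $m(Y)$,
and does not decrease $\dim Z(H)$. By the first paragraph we may then assume
that $Y$ has no stable tuple. So $Y\subseteq H^\circ\cdot P^t$ for some
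$P=P_\lambda\ne H$. Write $L=L_\lambda$. Since $P$ meets every $D_i$, we have
$PH^\circ=H$. Hence $P$ does not contain $H^\circ$, and $\dim L<\dim H$.

The variety $Y$ is the image of $H^\circ\times^{P^\circ}(Y\cap P^t)$, so
$$\dim Y\le\tfrac12(\dim H-\dim L)+\sum_{i=1}^t\dim(D_i\cap P).$$
Choose $L^\circ$-classes $E_i\subseteq\overline{D_i}$ as in
Lemma~\ref{lem:half}, and put $Y'=E_1\times\cdots\times E_t$. Then
$$\dim Y\le\tfrac12(\dim H-\dim L)+\tfrac12(\dim Y+\dim Y'),$$
that is,
$$\dim Y-\dim H\le\dim Y'-\dim L.$$
Moreover $Y'\subseteq\overline Y$ and $Z(H)\le Z(L)$. The inductive hypothesis
for $L$ now yields
$$m(Y)\ge m(Y')\ge\dim Y'-\dim L+\dim Z(L)\ge\dim Y-\dim H+\dim Z(H),$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
Put $X=C_1\times\cdots\times C_t$. If $L$ and the $E_i$ are as in the
statement, then $Y=E_1\times\cdots\times E_t$ lies in $\overline X$. By
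Proposition~\ref{prop:key},
$$m(X)\ge m(Y)\ge\dim Y-\dim[L,L].$$

We show by induction on $\dim G$ that equality holds for some choice. If $X$
has a stable tuple, take $L=G$ and $E_i=C_i$. Otherwise
$X\subseteq G\cdot P_\lambda^t$ with $P_\lambda\ne G$. A tuple in
$X\cap P_\lambda^t$ has the same image under $\pi_G$ as its limit in
$L_\lambda^t$. By Lemma~\ref{lem:half} these limits lie in finitely many
products $Y'$ of classes of $L_\lambda$, each contained in $\overline X$. So
$m(X)=m(Y')$ for one of them. A Levi subgroup of $L_\lambda$ is a Levi subgroup
of $G$, and the inductive hypothesis for $L_\lambda$ and $Y'$ finishes the
proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Irreducible and generating tuples}   \label{sec:gen}

From now on $G$ is simple and $X=C_1\times\cdots\times C_t$.

\begin{lem}   \label{lem:compare}
 Suppose that $X$ contains an irreducible tuple. Then $m(X)=e(G)>0$. If $H$ is
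 a reductive subgroup of $G$ and
 $\emptyset\ne Y\subseteq\overline X\cap H^t$, then $m(Y)\le e(G)$, and
 equality implies that every irreducible tuple of $X$ lies in $X_H$.
\end{lem}

\begin{proof}
The center of $G$ is finite, so $m(X)=e(G)$ by Proposition~\ref{prop:key}. The
irreducible variety $\overline{\pi_G(X)}$ contains $\overline{\pi_G(Y)}$, which
gives $m(Y)\le e(G)$. If equality holds, the two closures coincide. Since
$\pi_G(H^t)$ is closed, it then contains $\pi_G(X)$. Thus for an irreducible
$y\in X$ the fiber of $\pi_G$ through $y$ meets $H^t$. By
Lemma~\ref{lem:stable} this fiber is $G\cdot y$, so $y\in X_H$.

Finally, let $H$ be a maximal torus. Each $\overline{C_i}$ meets $H$, and no
tuple in $H^t$ is irreducible. Taking $Y=\overline X\cap H^t$ we obtain
$0\le m(Y)<e(G)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:irred}}
Suppose that $\delta(P)>0$ for every maximal parabolic subgroup $P$. By
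Lemma~\ref{lem:count} the finitely many sets $X_P$ do not cover $X$, so $X$
contains an irreducible tuple.

Now assume that $X$ contains an irreducible tuple. We prove (a) and (b); note
that (a) includes the converse of what we have just shown.

Let $P=P_\lambda$ be a proper parabolic subgroup and $L=L_\lambda$. Every class
of $G$ meets $P$. Choose classes $E_i\subseteq\overline{C_i}$ of $L$ as in
Lemma~\ref{lem:half}, and let $Y$ be their product. As
$\dim P=\frac12(\dim G+\dim L)$, that lemma gives
$$2e(P)\le e(G)+\dim Y-\dim L.$$
No tuple in $L^t$ is irreducible. Hence, by Proposition~\ref{prop:key} and
Lemma~\ref{lem:compare},
$$\dim Y-\dim L\le m(Y)-\dim Z(L)<e(G)-\dim Z(L).$$
It follows that $2\delta(P)=2e(G)-2e(P)>\dim Z(L)$, which is (a).

Let $H$ be a reductive subgroup. If some $C_i$ misses $H$, then
$\delta(H)=+\infty$ and $X_H$ is empty, in agreement with (b). Otherwise, by
Theorem~\ref{thm:fusion}, each $C_i\cap H$ contains an $H^\circ$-class $D_i$ of
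the same dimension as $C_i\cap H$. Let $Y$ be the product of the $D_i$.
Proposition~\ref{prop:key} and Lemma~\ref{lem:compare} give
$$e(H)=\dim Y-\dim H\le m(Y)\le e(G).$$
So $\delta(H)\ge0$. If $\delta(H)=0$ then $m(Y)=e(G)$, and every irreducible
tuple of $X$ lies in $X_H$. Conversely, if $X_H$ contains all irreducible
tuples of $X$, then it is dense in $X$, and $\delta(H)\le0$ by
Lemma~\ref{lem:count}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Clearly (ii) implies (i). A tuple which topologically generates $G$ is
irreducible and lies in no $X_H$ with $H\ne G$. So (i) implies (iv) by
Theorem~\ref{thm:irred}. A maximal closed subgroup of $G$ is parabolic or
reductive by the Borel--Tits theorem \cite[Thm.~30.4]{Hu}, so (iv) implies
(iii).

It remains to deduce (ii) from (iii). This is the direction known from
\cite{BGG1}, and we include an argument. Every proper closed subgroup of
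positive dimension lies in a maximal one. Indeed, if $M$ is a proper closed
overgroup of it of largest dimension, then $N_G(M^\circ)$ is maximal. By
\cite[Cor.~3]{LS} the maximal closed subgroups of positive dimension form
finitely many conjugacy classes. So by (iii) and Lemma~\ref{lem:count} there is
a dense open subset $X_0$ of $X$ in which each tuple either generates a finite
group or topologically generates $G$. We must find a tuple generating an
infinite group in each non-empty open subset $O$ of $X_0$.

By Theorem~\ref{thm:irred} and Lemma~\ref{lem:compare} we have $m(X)>0$. Embed
$G$ in $\GL_n$, and regard each $y\in X$ as a representation of the free group
of rank $t$. Suppose that for every word $w$ the characteristic polynomial of
$w(y)$ is constant on $X$. By the Brauer--Nesbitt theorem these representations
then have isomorphic semisimplifications. So $X$ maps to a single point of
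$\GL_n^t\quo\GL_n$, and $m(X)=0$, a contradiction.

Hence, for some word $w$, some coefficient of the characteristic polynomial of
$w(y)$ is non-constant on $X$. On $O$ it takes all but finitely many values in
$k$. As $k$ is not algebraic over a finite field, infinitely many elements of
$k$ are not integral over the image of $\ZZ$. If the coefficient takes such a
value at $y\in O$, then $w(y)$ has infinite order. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dense products of classes}   \label{sec:dense}

We compare density of the product with the existence of an irreducible tuple.
One implication holds in every characteristic.

\begin{lem}   \label{lem:notdense}
 If $C_1\cdots C_t$ is dense in $G$, then $X$ contains an irreducible tuple.
\end{lem}

\begin{proof}
If not, then $X\subseteq G\cdot P^t$ for a proper parabolic subgroup $P$. Let
$\chi$ be a non-trivial linear character of $P$. By Lemma~\ref{lem:half} it
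takes finitely many values on each $C_i\cap P$. So $C_1\cdots C_t$ lies in the
union of the conjugates of $\chi^{-1}(F)$ for some finite set $F$. This union
has dimension at most $\dim G/P+\dim P-1<\dim G$.
\end{proof}

For the converse we use a familiar tangent space computation. Given
$y=(y_1,\ldots,y_t)\in X$, consider
$$\varphi_y:G^t\to G,\qquad
  (g_1,\ldots,g_t)\mapsto g_1y_1g_1^{-1}\cdots g_ty_tg_t^{-1}.$$
After right translation, its differential at the identity is
$$(\xi_1,\ldots,\xi_t)\mapsto
  \sum_{i=1}^t\Ad(y_1\cdots y_{i-1})(1-\Ad\,y_i)\,\xi_i .$$
Suppose that $\fg=\Lie(G)$ has a non-degenerate invariant bilinear form. A
vector $\eta$ is orthogonal to the image if and only if $y_i$ fixes
$\Ad(y_1\cdots y_{i-1})^{-1}\eta$ for each $i$. By induction on $i$ this says
that every $y_i$ fixes $\eta$. Thus
\begin{equation}   \label{eq:diff}
 \operatorname{im}d\varphi_y=(\fg^{\langle y_1,\ldots,y_t\rangle})^\perp .
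\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
For (a), by Theorem~\ref{thm:irred} and Lemma~\ref{lem:notdense}, we need only
show that $\varphi_y$ is dominant when $y$ is irreducible. This is unaffected
by isogenies, so we may take $G$ simply connected. If $G=\SL_n$, apply
\eqref{eq:diff} to $\GL_n$ with the trace form. By Schur's lemma the fixed
vectors are the scalars, so the image of the differential has dimension
$n^2-1$. Hence the product of the classes is dense in $\SL_n$.

In the other types $p$ is zero or very good. Then $\fg$ has a non-degenerate
invariant form, and the fixed space of any subgroup on $\fg$ is the Lie algebra
of its centralizer (see \cite[Thm.~1.2]{BMRT}). The centralizer of $y$ is
finite by Lemma~\ref{lem:stable}. So $d\varphi_y$ is surjective and $\varphi_y$
is dominant.

For (b), suppose that $\delta(P)>0$ for all maximal parabolic subgroups $P$,
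and let $H$ be a reductive subgroup with $\delta(H)\le0$. By
Theorem~\ref{thm:irred}, $X_H$ is dense in $X$. By (a), the union of the
conjugates of $H$ is then dense in $G$. The power map $g\mapsto g^{|H:H^\circ|}$
is dominant on $G$, so the same holds for $H^\circ$. Therefore a maximal torus
of $H^\circ$ has dense image in $G\quo G$, and $H$ has the same rank as $G$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}   \label{sec:ex}

The first example shows that a subgroup which violates the inequality need not
contain a conjugate of a generic tuple.

\begin{exmp}   \label{ex:excess}
Let $G=\SL_{12}$ and $t=2$. Let $x_1$ be semisimple with eigenvalue
multiplicities $11$ and $1$. Let $x_2$ be semisimple with one eigenvalue of
multiplicity $6$ and six simple eigenvalues. If $P$ is the stabilizer of a
$6$-space, then $\dim G/P=36$, and the fixed loci of $x_1$ and $x_2$ have
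dimensions $30$ and $9$. So $\delta(P)=-3$. For a generic pair in $X$, however,
the natural module is the direct sum of an irreducible module of dimension $7$
and a $5$-space on which both elements act as scalars. Such a pair stabilizes
no $6$-space. It is of course reducible, as Theorem~\ref{thm:irred} predicts.
\end{exmp}

Next we see that the reductive subgroups cannot be left out of
Theorem~\ref{thm:main}.

\begin{exmp}   \label{ex:reflections}
Let $G=\SO_{2n+1}$ with $p\ne2$. Take $t=2n$ and let each $-x_i$ be a
reflection. For a generic tuple the reflecting vectors span a non-degenerate
hyperplane, on which the reflections act irreducibly. The tuple is therefore
irreducible in $G$, and $\delta(P)>0$ for all proper parabolic subgroups $P$.
Let $H$ be the stabilizer of a non-degenerate line. Then $\dim G/H=2n$ and
$\dim(G/H)^{x_i}=2n-1$. So $\delta(H)=0$, in agreement with
Theorem~\ref{thm:irred}(b).
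\end{exmp}

Finally, Theorem~\ref{thm:main}(iv) does not extend to all proper subgroups.

\begin{exmp}   \label{ex:unipotent}
Let $G=\SL_2$ with $p=0$ and $t=2$, and let $x_1,x_2$ be non-trivial unipotent
elements. Two such elements with different fixed lines topologically generate
$G$. If $U$ is a maximal unipotent subgroup, then $G/U=k^2\setminus\{0\}$ and
each $x_i$ has a fixed locus of dimension $1$. So $\delta(U)=0$.
\end{exmp}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Compact groups and symmetric spaces}   \label{sec:compact}

Let $K$, $T$, $\Phi$, $W$ and the $x_i$ be as in Theorem~\ref{thm:compact}. Let
$G$ be the complexification of $K$, and let $r$ be its rank.

\begin{lem}   \label{lem:roots}
 If $P$ is a standard parabolic subgroup of $G$ whose Levi subgroup has root
 system $\Psi$, then
 $$2\delta(P)=(t-1)\,|\Phi\setminus\Psi|
   -\sum_{i=1}^t\max_{w\in W}|w\Phi_i\setminus\Psi|.$$
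\end{lem}

\begin{proof}
We have $2\dim G/P=|\Phi\setminus\Psi|$. The fixed locus of the semisimple
element $x_i$ on $G/P$ is smooth, projective and stable under the
complexification of $T$. So each of its components contains a point $wP$ with
$w\in W$. The tangent space to the fixed locus at $wP$ is the fixed space of
$x_i$ on the tangent space to $G/P$, and has dimension
$\frac12|w^{-1}\Phi_i\setminus\Psi|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compact}}
It is clear that (iii) implies (ii). If (ii) holds, then $x_1^K\cdots x_t^K$
has positive measure. By Sard's theorem the multiplication map
$x_1^K\times\cdots\times x_t^K\to K$ is a submersion at some point, which gives
(i). If (i) holds, then $C_1\cdots C_t$ is Zariski dense in $G$, and (iv)
follows from Corollary~\ref{cor:dense} and Lemma~\ref{lem:roots}.

Assume (iv). We prove (iii) by a character estimate of the kind used in
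\cite{GH1, Wr}, taking the exponents from Theorem~\ref{thm:irred}(a). Let
$\chi_\nu$ be the irreducible character of $K$ with highest weight $\nu$, and
let $d_\nu$ be its degree. As in the finite case \cite[Lemma~2.2]{GMT}, the
measure $\mu_i$ acts in this representation as the scalar
$\chi_\nu(x_i)/d_\nu$. By Plancherel's theorem it suffices to show that
\begin{equation}   \label{eq:plancherel}
 \sum_\nu\Bigl(d_\nu^{\,1-t}\prod_{i=1}^t|\chi_\nu(x_i)|\Bigr)^2<\infty .
\end{equation}

Let $\rho$ be half the sum of the positive roots. Differentiate Weyl's
character formula at $x_i$, once in the direction of each root in $\Phi_i^+$.
This gives
$$|\chi_\nu(x_i)|\le c\sum_{w\in W}\ \prod_{\alpha\in\Phi_i^+}
  |(\nu+\rho,w\alpha)|$$
with $c$ independent of $\nu$. Also $d_\nu$ is a constant multiple of
$\prod_{\alpha\in\Phi^+}(\nu+\rho,\alpha)$. So it is enough to fix
$w_1,\ldots,w_t\in W$ and to show that
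$$A(\nu)=\prod_{\alpha\in\Phi^+}(\nu+\rho,\alpha)^{1-t}\
  \prod_{i=1}^t\prod_{\alpha\in\Phi_i^+}|(\nu+\rho,w_i\alpha)|$$
is square summable.

Write $\nu+\rho=\sum_jn_j\omega_j$ in terms of the fundamental weights, so that
the $n_j$ are positive integers. Splitting the sum into $r!$ parts and
renumbering the simple roots in each, we may assume that
$n_1\ge\cdots\ge n_r$. Put $n_{r+1}=1$. For $0\le j\le r$ let $\Psi_j$ be the
subsystem spanned by the simple roots with index greater than $j$, and set
$$2\varepsilon_j=(t-1)\,|\Phi\setminus\Psi_j|
  -\sum_{i=1}^t|w_i\Phi_i\setminus\Psi_j|.$$
Then $\varepsilon_0=0$. For $j\ge1$, a Levi subgroup with root system $\Psi_j$
has center of dimension $j$. So $2\varepsilon_j\ge j+1$ by
Lemma~\ref{lem:roots} and Theorem~\ref{thm:irred}(a).

If $\alpha\in\Psi_{j-1}\setminus\Psi_j$, then $|(\nu+\rho,\alpha)|$ lies
between two fixed positive multiples of $n_j$. Hence, for a constant $c'$,
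$$\begin{aligned}
 A(\nu)^2&\le c'\prod_{j=1}^rn_j^{\,2\varepsilon_{j-1}-2\varepsilon_j}
   =c'\prod_{j=1}^r\Bigl(\frac{n_{j+1}}{n_j}\Bigr)^{2\varepsilon_j}
   \le c'\prod_{j=1}^r\Bigl(\frac{n_{j+1}}{n_j}\Bigr)^{j+1}\\
  &=\frac{c'}{n_1^2\,n_2\cdots n_r}
   \le\frac{c'}{(n_1\cdots n_r)^{1+1/r}}.
\end{aligned}$$
The last expression is summable, and \eqref{eq:plancherel} follows. \qed

\subsection{Adjoint orbits and double cosets}
We first pass to the Lie algebra $\mathfrak k$ of $K$.

\begin{cor}   \label{cor:adjoint}
 Let $a_1,\ldots,a_t\in\Lie(T)$ be non-zero, and let $\Phi_i$ be the set of
 roots vanishing on $a_i$. Then $\Ad(K)a_1+\cdots+\Ad(K)a_t$ has non-empty
 interior in $\mathfrak k$ if and only if \eqref{eq:roots} holds for every
 $\Psi$ as in Theorem~\ref{thm:compact}{\rm(iv)}.
\end{cor}

\begin{proof}
At a tuple $(b_1,\ldots,b_t)$ of conjugates of the $a_i$, the differential of
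the addition map has image $\sum_i[\mathfrak k,b_i]$. This is the orthogonal
complement of the common centralizer of the $b_i$. By Sard's theorem, the sum
of the orbits has non-empty interior precisely when this common centralizer is
zero for some tuple. For small $s>0$ the element $x_i=\exp(sa_i)$ has the same
centralizer in $\mathfrak k$ as $a_i$. By \eqref{eq:diff} and Sard's theorem,
the same condition is therefore equivalent to
Theorem~\ref{thm:compact}(i) for these $x_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symm}]
Let $\Pi$ be the set of $a\in\fa$ with
$e^a\in\cK e^{a_1}\cK\cdots\cK e^{a_t}\cK$. By the Cartan decomposition, this
product has non-empty interior if and only if $\Pi$ has non-empty interior in
$\fa$. Kapovich, Leeb and Millson \cite{KLM1, KLM2} proved that
$$\Pi=\fa\cap\bigl(\Ad(\cK)a_1+\cdots+\Ad(\cK)a_t\bigr),$$
and that $\Pi$ depends only on the $a_i$ and on the reflection group $W$ acting
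on $\fa$. We may thus replace $\cG$ by a complex simple group with root system
$\Phi$. Then $\cK$ is its compact form, and the result is
Corollary~\ref{cor:adjoint}.
\end{proof}

We close with the family left undecided in \cite{GH2}.

\begin{exmp}   \label{ex:Dn}
Let $\Phi=\{\pm e_i\pm e_j\}$ be of type $D_n$, $n\ge4$, and let $t=2$. Take
$$\Phi_1=\{e_i-e_j\mid i\ne j\},\qquad
  \Phi_2=\{e_i-e_j\mid i\ne j,\ i,j<n\}.$$
Changing the signs of $\lfloor n/2\rfloor$ coordinates carries $\Phi_1$ to a
subsystem $\Psi$ of type $A_{n-1}$, which is $W$-conjugate to one spanned by
$n-1$ simple roots. We have $|\Phi\setminus\Psi|=n(n-1)$ and
$|\Phi_1\setminus\Psi|=2\lfloor n^2/4\rfloor$. Any sign change of the first
$n-1$ coordinates is induced by an element of $W$. So some $w\in W$ satisfies
$|w\Phi_2\setminus\Psi|=2\lfloor(n-1)^2/4\rfloor$. Since
$$2\lfloor n^2/4\rfloor+2\lfloor(n-1)^2/4\rfloor=n(n-1),$$
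the inequality \eqref{eq:roots} fails. For every $n$, the sum of the two
adjoint orbits therefore has empty interior, and the convolution of their
invariant measures is singular.
\end{exmp}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
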